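\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\D}{\,\mathrm{d}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\Ao}{\mathfrak{A}_0}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\Proof}{\noindent{\it Proof:} }
\newcommand{\QED}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Return to equilibrium in the interacting\\ Bose gas in one and two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the infinite continuum Bose gas with a translation
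invariant pair interaction, at any positive temperature and any chemical
potential. On the line, every pure phase returns to equilibrium in the time
mean. The interaction may be singular and of long range; the Lieb--Liniger,
Calogero and Lennard-Jones gases are included. If the potential is smooth,
superstable and exponentially decaying, the Liouvillean has purely absolutely
continuous spectrum apart from the translation invariant vectors, and no time
mean is needed. In the plane we prove, for analytic potentials, that every
conserved observable belongs to the centre and that every pure phase is weakly
mixing. The coupling need not be small or repulsive, and there is no
ultraviolet cutoff.
\end{abstract}

\section{Introduction}

Does an infinite quantum system forget a local disturbance of its thermal
state? This property, called return to equilibrium, has been studied since the
early seventies \cite{Ro}, and decay of time correlations is a hypothesis in
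several basic results of algebraic statistical mechanics \cite{HKT,BR}. The
question is a spectral one. One has to show that the generator of the time
evolution in the thermal representation, the Liouvillean, has no eigenvectors
besides the obvious ones, or better, no other singular spectrum. Relaxation is
well understood for ideal gases \cite{LaR}, for a weak interaction acting in a
bounded region \cite{BM}, and for a small system coupled to a free reservoir
\cite{JP,BFS}.

A gas whose particles all interact with one another is a different matter,
because it contains no free dynamics to carry the disturbance away. Even the
definition of its time evolution is delicate; see \cite{Ru,Bu} and, for lattice
bosons, \cite{DLL}.

The closest earlier work is that of Narnhofer and Thirring \cite{NT1,NT2}, to
whom the idea is due that Galilei invariance should turn clustering in space
into clustering in time. They treat fermions whose interaction is cut off at
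large relative velocities. They obtain a topological form of mixing, and decay
of time correlations in the tracial state or under additional clustering
assumptions; see also \cite{Na}. For relativistic fields, mixing is known for
certain states close to a given one \cite{JNW}. For lattice systems, Ampelogiannis and
Doyon \cite{AD} proved ergodicity along almost every ray in space-time, which
leaves the time axis undecided. We know of no published theorem on the time
ergodicity of the Gibbs states of a continuum Bose gas with an ordinary pair
potential. We shall prove three such theorems.

The mechanism is easily described in classical terms. The mean velocity of the
gas in a cube of side $R$ has thermal fluctuations of order $R^{-d/2}$. If the
centre of the cube does not feel the boundary before time $T$, it is displaced
during this time by a random vector of length $TR^{-d/2}$. On the line this
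length is large, and it wipes out all memory of position. In the plane it is at
best of order one, and the decision depends on logarithms. The proofs express
this picture through a localized generator $K$ of Galilei boosts. The
commutator $i[H,K]$ is a localized momentum, so that $K$ serves as a conjugate
operator. As with the usual virial theorem \cite{GG}, the difficulty is that an
eigenvector need not be regular with respect to $K$.

The paper is organized as follows. Section \ref{gas} introduces the model and
two static estimates on local boosts. In Section \ref{sing} we show that in one
dimension these estimates alone give return to equilibrium in the mean, see
Theorem \ref{mean}. No bound on the speed of propagation enters, which is why
point interactions and power laws are allowed.

Stronger conclusions require a light cone. In Section \ref{cone} we construct
one for smooth potentials, of radius $O(T\log T)$ in the analytic case, and
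obtain from it the infinite-volume dynamics. Section \ref{spec} contains the
main results: absolute continuity on the line, Theorem \ref{line}, and absence
of eigenvalues in the plane, Theorem \ref{plane}. For the latter we show that a
conserved quantity would force a certain amount of spectral weight onto every
dyadic frequency scale, and that these amounts are not summable.

Let us also say what is not proved. We have no result in three dimensions. In
the plane the potential has to be analytic, and we obtain weak mixing only.
Nor do we decide when the thermodynamic limit is a single phase; the theorems
are formulated so that they hold in either case.

\section{The gas and its local boosts} \label{gas}

\subsection{Thermal states}

Let $d\in\{1,2\}$. For an even integer $\ell$ let $\Lambda=(\R/\ell\Z)^d$,
identified with $[-\ell/2,\ell/2)^d$. On the bosonic Fock space $\FF$ over
$L^2(\Lambda)$ we consider the form sum
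\[
H=\dG(\tfrac12p^2-\mu)+V[v],\qquad
V[v]=\sum_{i<j}\sum_{m\in\ell\Z^d}v(x_i-x_j+m),
\]
with $v$ real and even. We fix $\beta>0$ and $\mu\in\R$ and put
\[
\rho=Z^{-1}e^{-\beta H},\quad \xi=\rho^{1/2},\quad
\omega_\ell(B)=\Tr\rho B,\quad \alpha_t(B)=e^{itH}Be^{-itH}.
\]
The total particle number is $N$. For $z\in\Z^d$, $1_z$ is the indicator of the
cell $z+[0,1)^d$, and $n_z=\dG(1_z)$. Constants $C,c>0$ do not depend on
$\ell$. We use three sets of assumptions.

\begin{itemize}
\item[$(a)$] $v=\varkappa\delta+w$, where $\varkappa\ge0$ ($\varkappa=0$ if
$d=2$), and $w$ is $C^2$ away from the origin with absolutely convergent
periodization. For all $\beta,\mu$ one has $\log Z=O(\ell^d)$. Moreover,
$V[w^*]\le C(V[w]+CN)$ for
\[
w^*(x)=\sup_{|y-x|\le|x|/2}\big(|y|\,|\nabla w(y)|+|y|^2|\nabla^2w(y)|\big).
\]
\item[$(b)$] $v$ is smooth, $|\partial^jv(x)|\le C_je^{-a_0|x|}$ for some
$a_0>0$ and all $j$, and $v$ is superstable:
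$\sum_{i<j}v(x_i-x_j)\ge\sum_z(cn_z^2-Cn_z)$ for all finite configurations in
$\R^d$.
\item[$(c)$] $v$ satisfies $(b)$ and extends holomorphically to a strip, with
$|v(x+iy)|\le Ce^{-a_0|x|}$ for $|y|\le a_0$.
\end{itemize}

Superstability passes to the torus by periodic repetition of a configuration,
and $(b)$ gives $V[w^*]\le C\sum n_z^2$. Hence $(b)$ implies $(a)$. For $d=1$,
assumption $(a)$ also covers the Lieb--Liniger gas $w=0$, $\varkappa>0$, whose
pressure is finite \cite{YY,DLP}, the potentials $|x|^{-s}$ with $s>1$, and the
Lennard-Jones potential. A positive Gaussian of any strength satisfies $(c)$.

Assume $(a)$. Since $Z\ge1$ and $\log Z$ is convex in $(\beta,\beta\mu)$, the
expectations of $N$ and $H$ are $O(\ell^d)$. Using $V[w]\ge-CN$ we get
\begin{equation}\label{dens}
\omega_\ell\big(\dG(p^2+1)+V[\varkappa\delta]+V[w^*]\big)\le C\ell^d .
\end{equation}

A {\it local observable} is a bounded operator on the Fock space over a bounded
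cube which commutes with the particle number. On such a cube $\dG(p^2+1)$ with
Neumann conditions has compact resolvent. By (\ref{dens}) and translation
invariance, every sequence of volumes therefore has a subsequence along which
all local density matrices converge in trace norm. We fix such a subsequence,
take all limits in $\ell$ along it, and call the limit state $\omega$.

Let $(\HH,\Omega)$ be the GNS space and vector of $\omega$, and $\MM$ the von
Neumann algebra generated on $\HH$ by the local observables. The translations
$\tau_y(B)=e^{-iy\cdot\dG(p)}Be^{iy\cdot\dG(p)}$ are implemented on $\HH$ by a
continuous unitary group. We denote by $\Pi_0$ the projection onto its
invariant vectors, and call $\omega$ a {\it pure phase} if
$\Pi_0\HH=\mathbb{C}\Omega$. This is the case whenever $\omega$ clusters in
space; for the cluster property at small activity see \cite{Gi}.

The boosts $\gamma_u(B)=e^{iu\cdot\dG(x)}Be^{-iu\cdot\dG(x)}$ commute with the
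translations on local observables. Let $W_0(f)$ be the gauge average of the
Weyl operator $W(f)=e^{i(a(f)+a^*(f))}$, and let $\Ao$ be the $*$-algebra
generated by the operators
\[
\int F(u,y)\,\gamma_u\tau_y(W_0(f))\D u\D y,\qquad f,F\in C_0^\infty .
\]
It is translation invariant and, $\omega$ being locally normal, strongly dense
in $\MM$. For $B\in\Ao$ the map $(u,y)\mapsto\gamma_u\tau_yB$ is smooth in
norm. We fix a unit vector $\ve$ and write $\partial B$ for the derivative of
$\tau_{s\ve}B$ at $s=0$. Constants may depend on the observables under
consideration unless we say otherwise.

Finally, let $\LL_\ell=[H,\cdot\,]$ act on the Hilbert--Schmidt operators, and
let $\nu^\ell_B$ be its spectral measure for the vector $B\xi$. Since
$\xi B=e^{-\beta\LL_\ell/2}B\xi$,
\begin{equation}\label{kms}
e^{-\beta\lambda}\D\nu^\ell_B(\lambda)=\D\nu^\ell_{B^*}(-\lambda).
\end{equation}
We shall use the scalar product and the norm
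\[
(A|B)=\Tr(\xi A^*\xi B)=\langle A\xi,e^{-\beta\LL_\ell/2}B\xi\rangle,
\qquad \tn{B}=\sup_{\|A\|\le1}|(A|B)|\le\|B\xi\|_2 .
\]
Both are invariant under $\alpha_t$ and $\tau_y$.

\subsection{Two static estimates}

Let $R\ge1$, $\ell\ge8R$ and $\Lambda_R=[-R,R)^d$. Take a real
$\chi\in C_0^\infty((-3,3)^d)$ equal to one on $[-2,2]^d$, put
$g(x)=(\ve\cdot x)\chi(x/R)$, and define
\[
K=\dG(g),\qquad P=\tfrac12\dG(\nabla g\cdot p+p\cdot\nabla g),\qquad
Q=\tfrac12\dG(|\nabla g|^2).
\]
The interaction commutes with $K$, so
\[
H_u:=e^{-iuK}He^{iuK}=H+uP+u^2Q,\qquad i[H,K]=P .
\]
If $B\in\Ao$ is localized in $\Lambda_R$, then $[K,B]$ is bounded and
independent of $R$, and $-i[P,B]=\partial B$. We set
$\xi_u=e^{-iuK}\xi e^{iuK}$ and $\eta=\partial_u\xi_u|_{u=0}=-i[K,\xi]$.

The following lemma is in the tradition of Mermin's argument \cite{Me}, in the
relative entropy form of \cite{FP}.

\begin{lem}\label{static}
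Under assumption $(a)$,
\[
\|\eta\|_2\le CR^{d/2},\qquad \|[P,\xi]\|_2\le CR^{d/2-1},
\]
\[
\|(\alpha_t(P)-P)\xi\|_2\le C(1+|t|)R^{d/2-1}.
\]
\end{lem}

\Proof The relative entropy satisfies
$S(\sigma|\rho)\ge\|\sigma^{1/2}-\rho^{1/2}\|_2^2$. For a unitary $W$ this reads
\[
\|W\xi W^*-\xi\|_2^2\le\beta\,\omega_\ell(W^*HW-H).
\]
Add the inequalities for $W=e^{\pm isK}$, divide by $2s^2$ and let $s\to0$. The
result is $\|\eta\|_2^2\le\beta\omega_\ell(Q)\le CR^d$.

We do the same with $e^{\pm isP}$, which moves every particle by the flow
$\phi_s$ of $\nabla g$. We need the symmetric second difference of
$e^{-isP}He^{isP}$ at $s=0$. The $j$-th derivatives of $\nabla g$ are
$O(R^{-j})$. Hence the kinetic energy contributes at most
$Cs^2R^{-2}\dG(p1_{\Lambda_{3R}}p+1_{\Lambda_{3R}})$. For a pair of points,
$r(s)=\phi_s(x)-\phi_s(y)$ obeys $|r'|\le C|r|/R$ and $|r''|\le C|r|/R^2$. For
small $s$ the second difference of $w(r(s))$ is thus at most
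$Cs^2R^{-2}w^*(x-y)$. The term $\delta(x-y)$ is multiplied by $1/\phi_s'(x)$,
whose second difference is $O(s^2R^{-2})$. The pair terms vanish unless one of
the particles is in $\Lambda_{3R}$. By (\ref{dens}) and translation invariance,
$\|[P,\xi]\|_2^2\le CR^{d-2}$.

The last bound follows because $[P,\xi]=(1-e^{-\beta\LL_\ell/2})P\xi$ and
$|e^{it\lambda}-1|\le C(1+|t|)\,|1-e^{-\beta\lambda/2}|$. \QED

The response of a correlation to the local boost is measured by
\[
\Psi(A,B)=\Tr(\eta A^*\xi B)+\Tr(\xi A^*\eta B).
\]
By the Schwarz inequality,
\begin{equation}\label{psi}
|\Psi(A,B)|\le\|\eta\|_2\,\|A\|\,\big(\|B\xi\|_2+\|\xi B\|_2\big),
\end{equation}
and the same holds with $A$ and $B$ interchanged on the right.

\section{Singular and long-range interactions on the line} \label{sing}

In this section $d=1$ and only $(a)$ is assumed. Let $A,B\in\Ao$ be localized in
$\Lambda_R$. From $K=\alpha_t(K)-\int_0^t\alpha_s(P)\D s$ we get
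\[
i[K,\alpha_tB]=\alpha_t(i[K,B])+t\,\alpha_t(\partial B)
+\int_0^t i[\alpha_t(P)-\alpha_s(P),\alpha_tB]\D s .
\]
We take the scalar product with $A$, which is legitimate since $K\xi$ and $P\xi$
are Hilbert--Schmidt. By cyclicity of the trace the left side becomes
$\Psi(A,\alpha_tB)+O(1)$. In the last commutator we estimate the two products
separately by Lemma \ref{static}. This yields the virial identity
\begin{equation}\label{virial}
\Psi(A,\alpha_tB)=t\,(A|\alpha_t\partial B)+O\big(1+(1+t^2)R^{-1/2}\big).
\end{equation}

Choose $A=\partial B$. Then $(A|\alpha_tA)$ is the Fourier transform of
$\D m_\ell=e^{-\beta\lambda/2}\D\nu^\ell_A$. By (\ref{kms}) we have
$\int\cosh(\beta\lambda/2)\D m_\ell\le\|A\|^2$, so these measures are tight.

\begin{lem}\label{atoms}
No weak limit point $m$ of the measures $m_\ell$ has an atom.
\end{lem}

\Proof After passing to a subsequence, the measures
$(1+e^{-\beta\lambda})\D\nu^\ell_B$ converge vaguely to a finite measure $\nu$.
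Fix $\lambda_0\in\R$ and a Schwartz function $f$ with $\int f=0$ and
$\int tf(t)\D t=1$. Put $\hat f(s)=\int e^{ist}f(t)\D t$ and
\[
X=T^{-2}\int f(t/T)\,e^{-i\lambda_0t}\,\alpha_t(B)\D t .
\]
As $\ell\to\infty$,
\[
T^2\big(\|X\xi\|_2^2+\|\xi X\|_2^2\big)\longrightarrow
\delta(T)^2:=\int|\hat f(T(\lambda-\lambda_0))|^2\D\nu(\lambda).
\]
Since $\hat f(0)=0$, we have $\delta(T)\to0$ as $T\to\infty$, whether or not
$\nu$ has an atom at $\lambda_0$. Integrating (\ref{virial}) against the kernel
of $X$ and using (\ref{psi}), we find for $T\ge1$
\[
\Big|\int\hat f'(T(\lambda-\lambda_0))\D m(\lambda)\Big|
\le C\Big(\frac{\sqrt R}{T}\,\delta(T)+\frac{T}{\sqrt R}+\frac1T\Big).
\]
Take $R=T^2/\epsilon^2$ and let $T\to\infty$. It follows that
$m(\{\lambda_0\})\le C\epsilon$ for every $\epsilon>0$. \QED

Now let $\sigma\le c_0\rho$ be a density matrix. It has the form
$\sigma=\xi Y\xi$ with $0\le Y\le c_0$, so that
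$\Tr\sigma\alpha_t(A)=(Y|\alpha_tA)$. Consider the time average of the rank one
operators $|\alpha_tA)(\alpha_tA|$. Bounding its norm by its Hilbert--Schmidt
norm, we obtain
\[
\frac1T\int_0^T|\Tr\sigma\alpha_t(\partial B)|^2\D t\le Cc_0^2
\bigg(\iint\frac{\D m_\ell(\lambda)\D m_\ell(\lambda')}
{1+T^2(\lambda-\lambda')^2}\bigg)^{1/2}.
\]
By Lemma \ref{atoms} and Dini's theorem, the double integral tends to zero as
$T\to\infty$, uniformly on the compact set of limit points of $m_\ell$.

The translates of $\sigma$ are also bounded by $c_0\rho$. We may therefore
integrate over translations and replace $\partial B$ by $\tau_yB-B$. Next,
$|\Tr\sigma\alpha_t(X)|\le c_0\|X\xi\|_2$, and for local $X$ the right side
converges to $c_0\|X\Omega\|$. The conclusion thus extends to every local $X$
such that $X\Omega$ lies in the closed span of the vectors $(\tau_yB-B)\Omega$.
This span is $(1-\Pi_0)\HH$, and we arrive at

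\begin{thm}\label{mean}
Let $d=1$ and assume $(a)$. If $X$ is a local observable with
$\Pi_0X\Omega=0$, then for every $c_0\ge1$
\[
\lim_{T\to\infty}\ \limsup_{\ell\to\infty}\ \sup_{\sigma\le c_0\rho}\
\frac1T\int_0^T|\Tr\sigma\alpha_t(X)|^2\D t=0 .
\]
This applies to $X=\tau_yB-B$ for any local $B$. In a pure phase it applies to
$X=B-\omega(B)$, so the gas returns to equilibrium in the mean.
\end{thm}

\noindent{\bf Remark:} The statistics entered only through the choice of $\Ao$.
With monomials in the fields in place of Weyl operators, the same proof works
for fermions.

\section{Propagation in the thermal state} \label{cone}

From now on we assume $(b)$. We shall approximate $\alpha_t(B)$ by a strictly
local observable. The plan is to remove the improbable states, prove a
Lieb--Robinson bound \cite{LiR} for what remains, and control the error by
stationarity. Similar plans have been used for classical oscillators \cite{MPPT}
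and lattice bosons \cite{KS,DLL}; for continuum fermions with a smeared
interaction see \cite{GNRS}. In the plane it will be essential that our
velocity grows only linearly with the cutoff.

The information we need about the Gibbs state is collected in a lemma whose
proof is deferred to the Appendix. Bounds of type $(i)$ go back to \cite{Pa}.

\begin{lem}\label{tails}
For large $\ell$,
\begin{itemize}
\item[$(i)$] $\omega_\ell(e^{cn_z})\le C$;
\item[$(ii)$] $\ell^{-d}\sum_p|p|^j\omega_\ell(a_p^*a_p)\le C_j$ for every $j$;
\item[$(iii)$] $\ell^{-d}\sum_pe^{c|p|}\omega_\ell(a_p^*a_p)\le C$ if $(c)$
holds.
\end{itemize}
\end{lem}

Here is a first consequence. The operator $W(f)^*HW(f)-H$ is a cubic polynomial
in the fields, every term of which contains $f$. It is relatively bounded with
respect to $(1+\sum_ze^{-a_0|z|/2}n_z)^2$, uniformly in $\ell$ and for $f$ in
bounded subsets of $C_0^\infty$. The elements of $\Ao$ are integrals of Weyl
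operators over such subsets, so
\begin{equation}\label{energy}
\sup_\ell\|\LL_\ell B\xi\|_2<\infty,\qquad B\in\Ao .
\end{equation}

\subsection{A truncated dynamics}

Let $1\le M\le R$, with $R$ an integer. Take $\zeta\in C_0^\infty(\R^d;[0,1])$
equal to one for $|p|\le3$, let $\mathcal G$ be the standard Gaussian density,
and put
\[
\mathcal E=\big(\tfrac12p^2\zeta(p/M)\big)*\mathcal G-\tfrac d2,\qquad
r(p)=\tfrac12p^2-\mathcal E(p).
\]
Then $0\le r\le C(1+p^2)$, and $r\le Ce^{-M^2/4}$ for $|p|\le2M$. The function
$\mathcal E$ is entire, with $|\mathcal E(p+iq)-\mathcal E(p)|\le CM$ for
$|q|\le1$. Off the diagonal, the kernel of $\mathcal E(p)$ on $L^2(\R^d)$ is
bounded by $CM^{d+2}e^{-|x-y|^2/2}$. Let $h$ be the compression of
$\mathcal E(p)$ to $L^2(\Lambda_R)$. Conjugation with $e^{q\cdot x}$ gives
\begin{equation}\label{free}
\|1_ze^{ith}1_{z'}\|\le Ce^{CM|t|-|z-z'|}.
\end{equation}

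Choose $f\in C_0^\infty((-2,2);[0,1])$ equal to one on $[-1,1]$, and put
$\varphi=f^2$. On the Fock space over $\Lambda_R$ define
\[
\tilde H=\dG(h)+\tilde V,\qquad
\tilde V=\frac12\sum_{i,j}v(x_i-x_j)\,
\varphi\Big(\frac{n_{z(i)}}M\Big)\varphi\Big(\frac{n_{z(j)}}M\Big),
\]
where $z(i)$ labels the cell containing $x_i$. Let $\tilde\alpha_t$ be the
corresponding evolution. It does not depend on $\ell$.

We write $(\ba\psi)(x)=a(x)\psi$, so that $\ba$ maps from $\FF$ to
$L^2\otimes\FF$. An operator $Y$ on $\FF$ acts on the latter space as
$1\otimes Y$, and commutators are understood in this sense. We put
\[
D(Y)=[\ba,Y],\qquad d_z(Y)=\max\big(\|1_zD(Y)\|,\|1_zD(Y^*)\|\big).
\]
For $B\in\Ao$ the numbers $d_z(B)$ are finite, and all but finitely many vanish.

\begin{lem}\label{lr}
There are $C,\kappa>0$, independent of $M$, $R$ and $B$, such that for
$B\in\Ao$ localized in $\Lambda_R$
\[
d_z(\tilde\alpha_tB)\le C_B\,e^{CM|t|-\kappa|z|}.
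\]
\end{lem}

\Proof Put $X_{z,k}=\dG(1_ze^{ik\cdot x})\varphi(n_z/M)$. Cutting $v$ off
smoothly near $z-z'$ and taking the Fourier transform, we get
\[
\tilde V=\sum_{z,z'}\int v_{z-z'}(k)\,X_{z,k}X_{z',-k}\D k,\qquad
\|v_m\|_{L^1}\le Ce^{-a_0|m|}.
\]
We claim that for $X=X_{z,k}$ and every bounded $Y$ commuting with $N$,
\begin{equation}\label{lip}
\begin{aligned}
\|X\|&\le CM,&\qquad \|[X,Y]\|&\le C\sqrt M\,d_z(Y),\\
\|D(X)\|&\le C\sqrt M,&\qquad \|[D(X),Y]\|&\le C\,d_z(Y).
\end{aligned}
\end{equation}

Let $b=1_z\ba$, so that $b^*b=n_z$. The self-adjoint operator
$\mathcal D=\left(\begin{smallmatrix}0&b^*\\b&0\end{smallmatrix}\right)$
satisfies $\|[\mathcal D,Y]\|\le d_z(Y)$. By the Fourier representation of
$F\in C_0^\infty(\R)$ it follows that
$\|[F(\mathcal D/\sqrt M),Y]\|\le C_Fd_z(Y)/\sqrt M$. We apply this to
$F(s)=s\psi(s^2)$ and read off the lower left block. For $\psi$ in a bounded
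subset of $C_0^\infty$, the operator $b_\psi=b\,\psi(n_z/M)$ thus obeys
\[
\|b_\psi\|\le C\sqrt M,\qquad
\|[b_\psi,Y]\|+\|[b_\psi^*,Y]\|\le Cd_z(Y).
\]
Since $X=b_f^*e^{ik\cdot x}b_f$, the first line of (\ref{lip}) follows. The
commutation relations give
\[
D(X)=e^{ik\cdot x}b_\varphi+M^{-1}X'b_\psi,\qquad
\psi(s)=M\big(\varphi(s)-\varphi(s-1/M)\big),
\]
where $X'$ is $X$ with $2M$ in place of $M$. This implies the second line.

By (\ref{lip}) and the Leibniz rule,
\begin{equation}\label{force}
\|1_z[D(\tilde V),Y]\|\le CM\sum_{z'}e^{-a_0|z-z'|}d_{z'}(Y).
\end{equation}
Let $Y_t=\tilde\alpha_tB$. From $[\ba,\tilde H]=h\ba+D(\tilde V)$ we obtain
\[
e^{-it\tilde H}D(Y_t)e^{it\tilde H}=e^{ith}D(B)
+i\int_0^te^{i(t-s)h}e^{-is\tilde H}[D(\tilde V),Y_s]e^{is\tilde H}\D s .
\]
In particular, $D(Y_t)$ is bounded. Fix $\kappa<\min(a_0,1)$ and put
$u(t)=\max_ze^{\kappa|z|}d_z(Y_t)$. By (\ref{free}) and (\ref{force}), for
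$t\ge0$,
\[
u(t)\le Ce^{CMt}u(0)+CM\int_0^te^{CM(t-s)}u(s)\D s .
\]
Gronwall's inequality finishes the proof, negative times being analogous. \QED

\subsection{Removal of the truncation}

Given a large time $T$, we choose
\begin{equation}\label{param}
M=\begin{cases}T^\epsilon&\text{under }(b),\\
C_1\log T&\text{under }(c),\end{cases}
\qquad R=\lceil C_2MT\rceil .
\end{equation}
Here $\epsilon\in(0,\frac14]$ is arbitrary, and $C_1,C_2$ are large constants
which do not depend on the observables.

\begin{lem}\label{approx}
Let $B\in\Ao$. For $T$ large, $\ell\ge8R$, $|t|\le T$ and $|u|\le1$,
\begin{gather}
\tn{\alpha_t\tau_{tu}\gamma_uB-\gamma_u\tilde\alpha_tB}\le CT^{-4},
\label{weak}\\
\|(\alpha_tB-\tilde\alpha_tB)\xi\|_2\le
2\,\nu^\ell_B\big(\{\beta\lambda\ge\log T\}\big)^{1/2}+CT^{-1/2}.
\label{strong}
\end{gather}
\end{lem}

\Proof The group $\alpha_t\tau_{tu}$ is generated by $H'=H-u\cdot\dG(p)$ and
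preserves $\tn{\cdot}$. The operator $Y_s=\gamma_u\tilde\alpha_sB$ evolves with
$\tilde H'=\dG(h_u)+\tilde V$, where $h_u$ is the compression of
$\mathcal E(p-u)$. By Duhamel's formula, the left side of (\ref{weak}) is at
most $T\sup_{|s|\le T}\tn{[H'-\tilde H',Y_s]}$.

Let $N_R$ count the particles in $\Lambda_R$. Up to terms commuting with $Y_s$,
\[
H'-\tilde H'=\ba^*k\,\ba+V',\qquad
k=\tfrac12(p-u)^2-h_u+1_{\Lambda_R}U_{\rm out}.
\]
Here $U_{\rm out}(x)$ is the potential created at $x$ by the particles outside
$\Lambda_R$. The term $V'$ is the interaction energy of the particles inside,
plus $\frac12v(0)N_R-\tilde V$. Thus
\[
|V'|\le CN_R^2\big(1\{n_z>M\text{ for some cell in }\Lambda_R\}+e^{-cR}\big),
\]
and Lemma \ref{tails} gives
$\tn{[V',Y_s]}\le2\|B\|\,\|V'\xi\|_2\le CR^{3d}e^{-cM}$.

Since $k$ commutes with $1\otimes Y_s$, we have in the form sense
\[
[\ba^*k\ba,Y_s]=\ba^*k\,D(Y_s)-D(Y_s^*)^*k\,\ba .
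\]
Consequently
\[
\tn{[\ba^*k\ba,Y_s]}\le\sum_{z\in\Lambda_R}\|1_zk\ba\xi\|_2\,
\big(\|1_zD(Y_s)\xi\|_2+\|1_zD(Y_s^*)\xi\|_2\big).
\]
On a cell in $\Lambda_R$ the operator $k$ is the sum of $r(p-u)$, of
$U_{\rm out}$, and of the part of $\mathcal E(p-u)$ whose kernel reaches
outside $\Lambda_R$. By translation invariance,
\[
\|1_zr(p-u)\ba\xi\|_2^2=\ell^{-d}\sum_pr(p-u)^2\omega_\ell(a_p^*a_p)
=:\epsilon_M^2 .
\]
By Lemma \ref{tails}, $\epsilon_M$ decays faster than any power of $M$, and
exponentially under $(c)$.

If $|z|\le R/2$, the first factor in the sum is at most
$\epsilon_M+CM^{d+2}e^{-cR}$. The second is at most
$4\|B\|\omega_\ell(N_R)^{1/2}$, because $Y_s$ commutes with $N_R$. If
$|z|>R/2$, the first factor is at most $CM^{d+2}$ and Lemma \ref{lr} bounds the
second. Altogether, the left side of (\ref{weak}) does not exceed
\[
CTR^{3d+2}\big(\epsilon_M+e^{-cM}+e^{CMT-\kappa R/2}\big),
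\]
which is $O(T^{-4})$ by (\ref{param}).

For (\ref{strong}) put $X=\alpha_tB-\tilde\alpha_tB$. Applying (\ref{weak}) to
$B^*B$ we get $\|(\tilde\alpha_tB)\xi\|_2^2\le\|B\xi\|_2^2+CT^{-4}$, and hence
\[
\|X\xi\|_2^2\le CT^{-4}+2\,|\langle(\alpha_tB)\xi,X\xi\rangle| .
\]
Split the scalar product according to whether $\beta\LL_\ell\ge\log T$ or not.
The first part is at most
$\nu^\ell_B(\{\beta\lambda\ge\log T\})^{1/2}\|X\xi\|_2$. The second is at most
$T^{1/4}\|B\|\,(X|X)^{1/2}$, and $(X|X)\le\|X\|\,\tn X\le CT^{-4}$. Solving the
quadratic inequality gives the claim. \QED

\begin{prop}\label{dyn}
The vector $\Omega$ is separating for $\MM$. There is a self-adjoint operator
$\LL$ on $\HH$, with $\Ao\Omega\subset D(\LL)$, such that
\[
\lim_\ell\omega_\ell(A^*\alpha_tB)=\langle A\Omega,e^{it\LL}B\Omega\rangle,
\qquad A,B\in\Ao,
\]
and $e^{-\beta\LL}$ is the modular operator of $(\MM,\Omega)$. Translation
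invariant elements of $\MM$ are central, and $\Pi_0\HH\subset\ker\LL$.
\end{prop}

\Proof By (\ref{energy}), the right side of (\ref{strong}) is $O(1/\log T)$
uniformly in $\ell$. For fixed $t$ the vectors $(\tilde\alpha_tB)\Omega$
therefore converge as $T\to\infty$. Their limits $U_tB\Omega$ satisfy
\[
\langle U_sA\Omega,U_tB\Omega\rangle=\lim_\ell\omega_\ell(A^*\alpha_{t-s}B).
\]
So the $U_t$ extend to isometries with $U_s^*U_t=U_{t-s}$, that is, to a unitary
group. By (\ref{energy}) it is continuous, $U_t=e^{it\LL}$, and
$B\Omega\in D(\LL)$. The measures $\nu_B^\ell$ converge weakly to the spectral
measure $\nu_B$ of $B\Omega$.

Relation (\ref{kms}) passes to the limit and gives
$\|e^{-\beta\LL/2}X\Omega\|=\|X^*\Omega\|$ for $X\in\Ao$. By Kaplansky's theorem
this holds for all $X\in\MM$. If $X\Omega=0$, we apply it to $AX$ with
$A\in\Ao$ and find $X^*A^*\Omega=0$, so $X=0$. As $\Omega$ is separating, the
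bounded family $\tilde\alpha_tB$ converges strongly in $\MM$. Its limit is
$U_tBU_t^*$, because $\tilde\alpha_t$ is multiplicative. Thus $\MM\Omega$ is
invariant under $U_t$, and so it is a core for $e^{-\beta\LL/2}$. This
identifies the modular operator.

The spatial averages of a local $B$ converge strongly to an element $\bar B$
with $\bar B\Omega=\Pi_0B\Omega$. It commutes with all local observables and is
therefore central. Every translation invariant element is a strong limit of
such $\bar B$. Finally, the modular group fixes the centre. \QED

We keep the notation $\alpha_t$ for the evolution $e^{it\LL}\cdot e^{-it\LL}$ of
$\MM$.

\section{Spectrum of the Liouvillean} \label{spec}

The approximants $\tilde\alpha_tB$ cannot distinguish a local boost from a
global one. To exploit this we need one more static bound.

\begin{lem}\label{smooth}
For real $u$ and all $j$, $\|\partial_u^j\xi_u\|_2\le C_jR^{jd/2}$.
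\end{lem}

\Proof In each particle sector, $H_z=H+zP+z^2Q$ is an entire family of
sectorial forms. For $z=u+is$ its real part is $H_u-s^2Q$, which is unitarily
equivalent to $H-s^2Q$. For matrices one has
$\|e^{A}\|_2\le\|e^{{\rm Re}\,A}\|_2$ \cite[Thm.~IX.3.1]{Bh}. This extends to
$A=-\beta H_z/2$ by compression to finitely many plane waves and the min-max
principle. With the Golden--Thompson inequality we get
\[
\|\xi_z\|_2^2\le Z^{-1}\Tr e^{-\beta(H-s^2Q)}\le\omega_\ell(e^{\beta s^2Q}).
\]
Now $Q$ is at most a constant times a sum of $O(R^d)$ numbers $n_z$. By Jensen's
inequality and Lemma \ref{tails}, the right side is bounded for
$|s|\le cR^{-d/2}$. Cauchy's estimate gives the result. \QED

For $A,B\in\Ao$, $|s|,|t|\le T$ and $u\in[-1,1]$ we compare
\[
\Phi(u)=\Tr\big(\xi_u(\tilde\alpha_sA)^*\xi_u\,\tilde\alpha_tB\big),\qquad
\Theta(u)=\big(\gamma_{u\ve}A\,\big|\,
\alpha_{t-s}\tau_{(t-s)u\ve}\gamma_{u\ve}B\big).
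\]
Since $g=\ve\cdot x$ on $\Lambda_R$, we have
$\Phi(u)=(\gamma_{u\ve}\tilde\alpha_sA|\gamma_{u\ve}\tilde\alpha_tB)$. Hence
Lemmas \ref{approx} and \ref{smooth} give
\begin{equation}\label{compare}
|\Phi(u)-\Theta(u)|\le CT^{-4},\qquad|\Phi''(u)|\le CR^d .
\end{equation}

\subsection{Absolute continuity on the line}

Let $d=1$, $A=B$, $s=0$ and $|t|=T$. Then
$\Theta(u)=(B|\alpha_t\tau_{tu}B)+O(|u|)$. Fix $y\in\R$ and put $X=\tau_yB-B$.
By (\ref{compare}),
\begin{align*}
(X|\alpha_tX)&=2\Phi(0)-\Phi(y/t)-\Phi(-y/t)+O(T^{-1})\\
&=O(RT^{-2}+T^{-1})=O(|t|^{-1+\epsilon}),
\end{align*}
uniformly for $\ell\ge8R$. In the limit $\ell\to\infty$ the left side becomes
the Fourier transform of $e^{-\beta\lambda/2}\D\nu_X$. It is square integrable,
so $\nu_X$ is absolutely continuous. The vectors $X\Omega$ span a dense subspace
of $(1-\Pi_0)\HH$. This proves the first assertion of

\begin{thm}\label{line}
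Let $d=1$ and assume $(b)$. Then $\ker\LL=\Pi_0\HH$, and on the orthogonal
complement the spectrum of $\LL$ is purely absolutely continuous. If $\omega$ is
a pure phase, then
\[
\lim_{|t|\to\infty}\omega'(\alpha_tB)=\omega(B)
\]
for every $B\in\MM$ and every normal state $\omega'$ on $\MM$.
\end{thm}

For the second assertion, note that $\Omega$ is cyclic for the commutant. Every
normal state is thus a norm limit of states given by vectors $Y'\Omega$ with
$Y'\in\MM'$. For these,
$\omega'(\alpha_tB)=\langle Y'^*Y'\Omega,e^{it\LL}B\Omega\rangle$, and the
Riemann--Lebesgue lemma applies.

\subsection{Absence of eigenvalues in the plane}

Now let $d=2$ and assume $(c)$, so that $R=O(T\log T)$. We fix self-adjoint
$A,B\in\Ao$ and begin with the counterpart of (\ref{virial}).

\begin{lem}\label{ward}
As $T\to\infty$,
\[
\limsup_\ell\ \sup_{|s|,|t|\le T}
\big|\Psi(\alpha_sA,\alpha_tB)-(t-s)(A|\alpha_{t-s}\partial B)\big|=o(T).
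\]
\end{lem}

\Proof We have $\Theta''=O(T^2)$. Comparing difference quotients with step
$T^{-3}$ in (\ref{compare}) gives $\Phi'(0)=\Theta'(0)+O(1)$, that is,
\[
\Psi(\tilde\alpha_sA,\tilde\alpha_tB)=(t-s)(A|\alpha_{t-s}\partial B)+O(1).
\]
The measures $\nu_A,\nu_B$ have finite second moments. The upper limit in $\ell$
of the right side of (\ref{strong}) is therefore $o(1/\log T)$. By (\ref{psi}),
removing the tildes costs $R\cdot o(1/\log T)=o(T)$. \QED

The argument of Lemma \ref{atoms} now fails by the factor $R/T\sim\log T$. To
compensate for it, we replace (\ref{psi}) by a bound which is quadratic in the
small quantity.

\begin{lem}\label{quad}
Let $Z_1,Z_2$ be self-adjoint, and suppose that the operators
$Z_i^{(y)}=\rho^yZ_i\rho^{-y}$ satisfy $\|Z_i^{(y)}\|\le1$ and
$\|Z_i^{(y)}\xi\|_2\le\delta$ for $|y|\le\frac12$. Then for every $k\ge2$
\[
|\Psi(Z_1,Z_2)|\le CR\,(\delta^2\log k+k^{-2}).
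\]
\end{lem}

\Proof Duhamel's formula gives
$\eta=-\beta\int_0^{1/2}\rho^yP\rho^{1/2-y}\D y$, and hence
\[
\Tr(\eta Z_1\xi Z_2)=-\beta\int_0^{1/2}
\Tr\big(P\,\xi\,(Z_1^{(y)})^*Z_2^{(1/2-y)}\xi\big)\D y .
\]
The other term of $\Psi$ has the same form. By polarization it suffices to
estimate $\Tr(P\xi X^*X\xi)$ for $\|X\|\le1$ and
$0<m:=\|X\xi\|_2^2\le\delta^2$.

The density matrix $\sigma=\xi X^*X\xi/m$ satisfies $\sigma\le\rho/m$, so
$S:=S(\sigma|\rho)\le\log(1/m)$. The inequality
$c\Tr\sigma n_z\le S+\log\omega_\ell(e^{cn_z})$ shows that
$\Tr\sigma Q\le CR^2(1+S)$. Moreover,
\[
0\le S(\sigma|\xi_u^2)=S+\beta\Tr\sigma(uP+u^2Q).
\]
The choice $u=\pm1/R$ gives $|\Tr\sigma P|\le CR(1+S)$. It remains to multiply
by $m$ and to use $m\log(1/m)\le2m\log k+k^{-2}$. \QED

Let $\Pi$ be the projection onto $\ker\LL$. The central step is

\begin{lem}\label{zero}
$\langle A\Omega,\Pi\,(\partial B)\Omega\rangle=0$.
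\end{lem}

\Proof Call this number $m_0$. Take a real $f\in C_0^\infty((-\frac12,\frac12))$
with $\int f=1$. For $S\ge1$ let $f_S$ be the convolution of $S^{-1}f(\cdot/S)$
with the standard Gaussian. We set
\[
B_S=\int f_S(t)\alpha_t(B)\D t,\qquad
\dot B_S=i[H,B_S]=-\int f_S'(t)\alpha_t(B)\D t,
\]
define $A_S,\dot A_S$ in the same way, and follow the quantity
\[
J(S)=\Psi(A_S,\dot B_S)
\]
through the dyadic scales. Throughout, $T=2^k$, and $R\le Ck2^k$ is given by
(\ref{param}).

\smallskip\noindent{\it The scale $S=T$.} Integrate Lemma \ref{ward} against
$-f_T(s)f_T'(t)$. This kernel has $L^1$ norm $O(1/T)$, and its tails outside
$[-T,T]^2$ contribute $O(e^{-cT^2})$. As $\ell\to\infty$ the main term becomes
\[
\langle A\Omega,e^{-\beta\LL/2}F_T(\LL)(\partial B)\Omega\rangle,\qquad
F_T(\lambda)=\frac{\mathrm d}{\mathrm d\lambda}
\big(\lambda|\hat f_T(\lambda)|^2\big).
\]
The functions $F_T$ are uniformly bounded and converge pointwise to the
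indicator of $\{0\}$. Therefore
\begin{equation}\label{start}
\lim_{k\to\infty}\limsup_\ell|J(2^k)-m_0|=0 .
\end{equation}

\smallskip\noindent{\it The last scale.} Put $k'=k+\lceil2\log_2k\rceil$. By
(\ref{psi}),
\begin{equation}\label{end}
|J(2^{k'})|\le CR\,2^{-k'}\le C/k .
\end{equation}

\smallskip\noindent{\it The scales in between.} Let $\dot\Psi$ be defined as
$\Psi$, with $\eta$ replaced by $i[H,\eta]=-i[P,\xi]$. By Lemma \ref{static}
the Hilbert--Schmidt norm of this operator is bounded independently of $R$.
Invariance of the trace gives
$\Psi(\dot X,Y)+\Psi(X,\dot Y)+\dot\Psi(X,Y)=0$, and so
\begin{align}
J(S)-J(2S)={}&\Psi(A_S-A_{2S},\dot B_S)-\Psi(\dot A_{2S},B_S-B_{2S})\nonumber\\
&-\dot\Psi(A_{2S},B_S-B_{2S}).\label{step}
\end{align}
Let $S=2^j$ and
\[
\delta_{j,\ell}^2=\int\min\big(|2^j\lambda|,|2^j\lambda|^{-1}\big)^2
\D(\nu^\ell_A+\nu^\ell_B)(\lambda).
\]
The limits $\delta_j=\lim_\ell\delta_{j,\ell}$ exist and do not depend on $k$.
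The sum over $j$ of the integrands is bounded, so that
\begin{equation}\label{sum}
\sum_j\delta_j^2<\infty .
\end{equation}
Let $Z$ be one of the operators $A_S-A_{2S}$, $B_S-B_{2S}$, $S\dot A_{2S}$,
$S\dot B_S$. Passing to $Z^{(y)}$ shifts the Gaussian in its kernel by
$i\beta y$. Hence $\|Z^{(y)}\|\le C$ and
$\|Z^{(y)}\xi\|_2\le C\delta_{j,\ell}$ for $|y|\le\frac12$. We apply Lemma
\ref{quad} to the first two terms of (\ref{step}), and the analogue of
(\ref{psi}) to the third. The result is
\[
\limsup_\ell|J(2^j)-J(2^{j+1})|
\le Ck2^{k-j}\big(\delta_j^2\log k+k^{-2}\big)+C\delta_j .
\]

Summing over $j$ and using (\ref{start}) and (\ref{end}), we find
\[
|m_0|\le o(1)+CE_k,\qquad
E_k=k\log k\sum_{j\ge k}2^{k-j}\delta_j^2+\sum_{j=k}^{k'}\delta_j .
\]
A given large $j$ belongs to $[k,k']$ for $O(\log j)$ values of $k$, all of
them at least $j/2$. By (\ref{sum}) and the Schwarz inequality,
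\[
\sum_{k\ge2}\frac{E_k}{k\log k}\le C\sum_j\delta_j^2
+C\sum_j\frac{\delta_j}{j}<\infty .
\]
But $\sum1/(k\log k)$ diverges. Hence $\liminf E_k=0$, and $m_0=0$. \QED

We can now determine the point spectrum.

\begin{thm}\label{plane}
Let $d=2$ and assume $(c)$. For all $\beta>0$ and $\mu\in\R$, and every
thermodynamic limit $\omega$, the following holds.
\begin{itemize}
\item[$(1)$] $\ker\LL=\Pi_0\HH$, and $\LL$ has no non-zero eigenvalue.
\item[$(2)$] The time invariant, the translation invariant and the central
elements of $\MM$ coincide.
\item[$(3)$] If $\omega$ is a pure phase, then for every $B\in\MM$ and every
normal state $\omega'$
\[
\lim_{T\to\infty}\frac1T\int_0^T|\omega'(\alpha_tB)-\omega(B)|\D t=0 .
\]
\end{itemize}
\end{thm}

\Proof By Lemma \ref{zero}, $\Pi(\partial B)\Omega=0$ for all $B\in\Ao$ and all
directions $\ve$. Since $\Ao$ is translation invariant, a vector orthogonal to
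all these $(\partial B)\Omega$ is translation invariant. Together with
Proposition \ref{dyn} this gives $\Pi=\Pi_0$.

If $X\in\MM$ is time invariant, then $X\Omega\in\Pi_0\HH$. As $\Omega$ is
separating, $X$ is translation invariant, hence central. Central elements are
time invariant, and $(2)$ follows.

Suppose that $\lambda$ is an eigenvalue. Averaging
$e^{-i\lambda t}\alpha_t(B)$ for a suitable $B$, we obtain $X\ne0$ in $\MM$ with
$\alpha_tX=e^{i\lambda t}X$. The partial isometry $W$ in its polar decomposition
satisfies the same relation. The projections $W^*W$ and $WW^*$ are time
invariant, hence central. Being equivalent, they are equal. Since
$\|W^*\Omega\|^2=e^{-\beta\lambda}\|W\Omega\|^2$, we get $\lambda=0$. This
completes $(1)$.

Assertion $(3)$ follows as in Theorem \ref{line}, with Wiener's theorem in place
of the Riemann--Lebesgue lemma. \QED

\noindent{\bf Remark:} Analyticity of $v$ was used only in Lemma
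\ref{tails}$(iii)$, which permits the choice $M=O(\log T)$. Under $(b)$ our
light cone has radius $T^{1+\epsilon}$, and this is too large for the summation
in Lemma \ref{zero}. In three dimensions even a linear cone would not suffice
for the present method, since the displacement $TR^{-3/2}$ tends to zero.

\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

{\it Proof of Lemma \ref{tails}:} Integrating
$-\beta\lambda\le s+e^{-\beta\lambda-s}$ against $\nu^\ell_X$ gives a form of
the energy-entropy inequality \cite[Sec.~5.3.1]{BR},
\begin{equation}\label{ee}
\beta\,\omega_\ell(X^*[X,H])\le s\,\omega_\ell(X^*X)+e^{-s}\omega_\ell(XX^*),
\qquad s\in\R .
\end{equation}
We also use $[\ba,H]=(\frac12p^2-\mu+U)\ba$, where $U(x)$ is the potential
created at $x$ by the particles.

All the expectations below are finite at fixed $\ell$. Indeed, superstability
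makes $\Tr e^{-\beta'H+CN}$ finite for all $\beta'>0$ and $C$. The Sobolev norms
of a normalized $N$-particle eigenfunction $\phi$ of energy $E$ grow
polynomially in $N$ and $|E|$. Under $(c)$, put
$q=\frac12a_0\min(|p_1|,n)$, with $p_1$ the momentum of the first particle. Then
$\|e^qV[v]e^{-q}\|\le C_\ell N^2$ uniformly in $n$. The identity
${\rm Re}\langle e^{2q}\phi,(H-E)\phi\rangle=0$ shows that half of the mass of
$e^q\phi$ lies in the region $|p_1|\le C_\ell(N+|E|^{1/2})$. Hence
$\|e^{a_0|p_1|/2}\phi\|\le2\exp C_\ell(N+|E|^{1/2})$, which is square summable
against the Gibbs weights.

\medskip\noindent$(i)$ Let $\theta$ be the periodization of
$\exp(-\sqrt{1+\kappa^2x^2})$, with $\kappa$ small. Then
$|\nabla\theta|\le\kappa\theta$, and $\theta\le1$ for large $\ell$. Put
\[
G=\dG(\theta),\qquad I=\ba^*\theta U\ba=\sum_{i\ne j}\theta(x_i)v(x_i-x_j),
\]
with $v$ periodized. Replacing $\theta(x_i)$ by $\min(\theta(x_i),\theta(x_j))$
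changes $I$ by at most $C\kappa\sum_z\theta(z)n_z^2$. The modified sum is an
integral over $t>0$ of twice the interaction energy of the particles in
$\{\theta>t\}$, to which superstability applies. For $\kappa$ small enough we
conclude, using the Schwarz inequality, that
\begin{equation}\label{super}
I\ge c\sum_z\theta(z)n_z^2-CG\ge c_1G^2-CG .
\end{equation}

Let $F=e^{\epsilon G}$ with $0<\epsilon\le1$, and let $e_p$ be the normalized
plane waves. We sum (\ref{ee}) over $p$, with $X=a(\sqrt\theta e_p)F$ and
$s=\beta p^2/4$. Write
$\langle Y\rangle_F=\omega_\ell(FYF)$ and
$\mathcal K=\dG(\sqrt\theta\,p^2\sqrt\theta)$. Since
$X=Fa(e^{\epsilon\theta}\sqrt\theta e_p)$, the right sides add up to at most
\[
\tfrac\beta4\langle\mathcal K\rangle_F+C\langle1+G\rangle_F .
\]
The left sides add up to $\beta$ times
\[
\big\langle\tfrac12\mathcal K-\tfrac12\dG(|\nabla\sqrt\theta|^2)-\mu G+I
\big\rangle_F+{\rm Re}\,\omega_\ell(FG[F,H]).
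\]
An integration by parts in configuration space shows that the last term equals
\[
-\tfrac12\,\omega_\ell\big(\nabla(FG)\cdot\nabla F\big)
\ge-\tfrac\epsilon2\langle(1+\epsilon G)G\rangle_F .
\]
For small $\epsilon$, (\ref{super}) therefore gives
$\langle G^2\rangle_F\le C\langle1+G\rangle_F$. As $G^2\ge C(1+G)+1$ for large
$G$, this implies $\omega_\ell(F^2)\le C$, and $(i)$ follows by translation
invariance.

\medskip\noindent$(ii)$ Let $\psi=\ell^{-d/2}\ba\xi$, an $L^2$ function on
$\Lambda$ with Hilbert--Schmidt values. From now on $G$ denotes the
multiplication operator $G(x)=1+\dG(\theta(\cdot-x))$ on such functions. It
dominates $U$ and each of its derivatives up to a constant, and it varies by a
bounded factor within a cell. By $(i)$ and H\"older's inequality,
\begin{equation}\label{weight}
\sup_{y\in\R^d}\|e^{cG}\psi(\cdot+y)\|\le C .
\end{equation}
Let $m(p)$ be a real monomial or exponential. Summing (\ref{ee}) with
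$X=m(p)a_p$ and $s=\beta p^2/4$, we obtain
\begin{equation}\label{mult}
\tfrac14\|p\,m\psi\|^2\le C_m+C\|m\psi\|^2+|\langle m\psi,mU\psi\rangle| .
\end{equation}

Take $m$ to be the $j$-th power of a component of $p$, and let $\nabla_1$ be
the corresponding derivative. By the Leibniz rule,
\[
\|\nabla_1^{j+1}\psi\|^2\le C+C\sum_{i\le j}\|G\nabla_1^i\psi\|^2 .
\]
Apply the interpolation inequality for intermediate derivatives in each cell and
for each configuration, with parameter $\epsilon/G$. It gives
\[
\|G\nabla_1^i\psi\|\le C\epsilon\|\nabla_1^{j+1}\psi\|
+C_\epsilon\|G^{j+1}\psi\| .
\]
Together with (\ref{weight}) this proves $(ii)$.

\medskip\noindent$(iii)$ For $|q|=a_0/4$ let $\psi_q=e^{q\cdot p}\psi$, and let
$\langle\cdot\rangle$ be the expectation in the normalized vector $\psi_q$. It
suffices to bound $\|\psi_q\|$, and we may suppose that $\|\psi_q\|\ge1$. By
$(c)$, the operator $e^{q\cdot p}Ue^{-q\cdot p}=U(x-iq)$ is bounded in modulus
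by $CG$. Hence (\ref{mult}) gives $\langle p^2\rangle\le C\langle G\rangle$.

For $\vartheta\in(\frac12,1)$ apply the three lines theorem to
$e^{c(1-z)G}e^{zq\cdot p/\vartheta}\psi$, first with $\min(G,n)$ in place of
$G$. By (\ref{weight}) and Jensen's inequality,
\[
\|\psi_q\|\,e^{c(1-\vartheta)\langle G\rangle}
\le\|e^{c(1-\vartheta)G}\psi_q\|
\le C^{1-\vartheta}\|\psi_{q/\vartheta}\|^\vartheta .
\]
Take logarithms, divide by $1-\vartheta$ and let $\vartheta\to1$. We get
\[
\log\|\psi_q\|\le C+\langle q\cdot p\rangle-c\langle G\rangle
\le C+C\langle G\rangle^{1/2}-c\langle G\rangle\le C .
\]
\QED

\begin{thebibliography}{99}

\bibitem{AD} D.~Ampelogiannis, B.~Doyon: Almost everywhere ergodicity in
quantum lattice models, arXiv:2112.12730.

\bibitem{BFS} V.~Bach, J.~Fr\"ohlich, I.M.~Sigal: Return to equilibrium,
{\em J. Math. Phys.} {\bf 41} (2000), 3985--4060.

\bibitem{Bh} R.~Bhatia: {\em Matrix Analysis}, Springer, New York 1997.

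\bibitem{BM} D.D.~Botvich, V.A.~Malyshev: Unitary equivalence of temperature
dynamics for ideal and locally perturbed Fermi-gas, {\em Commun. Math. Phys.}
{\bf 91} (1983), 301--312.

\bibitem{BR} O.~Bratteli, D.W.~Robinson: {\em Operator Algebras and Quantum
Statistical Mechanics 2}, 2nd ed., Springer, Berlin 1997.

\bibitem{Bu} D.~Buchholz: The resolvent algebra of non-relativistic Bose
fields: observables, dynamics and states, arXiv:1709.08107.

\bibitem{DLL} A.~Deuchert, J.~Lampart, M.~Lemm: Dynamics and equilibrium states
of infinite systems of lattice bosons, arXiv:2505.13170.

\bibitem{DLP} T.C.~Dorlas, J.T.~Lewis, J.V.~Pul\'e: The Yang--Yang
thermodynamic formalism and large deviations, {\em Commun. Math. Phys.}
{\bf 124} (1989), 365--402.

\bibitem{FP} J.~Fr\"ohlich, C.~Pfister: On the absence of spontaneous symmetry
breaking and of crystalline ordering in two-dimensional systems, {\em Commun.
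Math. Phys.} {\bf 81} (1981), 277--298.

\bibitem{GNRS} M.~Gebert, B.~Nachtergaele, J.~Reschke, R.~Sims: Lieb--Robinson
bounds and strongly continuous dynamics for a class of many-body fermion
systems in $\R^d$, {\em Ann. Henri Poincar\'e} {\bf 21} (2020), 3609--3637.

\bibitem{GG} V.~Georgescu, C.~G\'erard: On the virial theorem in quantum
mechanics, {\em Commun. Math. Phys.} {\bf 208} (1999), 275--281.

\bibitem{Gi} J.~Ginibre: Reduced density matrices of quantum gases I, II,
{\em J. Math. Phys.} {\bf 6} (1965), 238--251, 252--262.

\bibitem{HKT} R.~Haag, D.~Kastler, E.B.~Trych-Pohlmeyer: Stability and
equilibrium states, {\em Commun. Math. Phys.} {\bf 38} (1974), 173--193.

\bibitem{JNW} C.D.~J\"akel, H.~Narnhofer, W.F.~Wreszinski: On the mixing
property for a class of states of relativistic quantum fields,
arXiv:1005.4235.

\bibitem{JP} V.~Jak\v{s}i\'c, C.-A.~Pillet: On a model for quantum friction
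III. Ergodic properties of the spin-boson system, {\em Commun. Math. Phys.}
{\bf 178} (1996), 627--651.

\bibitem{KS} T.~Kuwahara, K.~Saito: Lieb--Robinson bound and almost-linear
light-cone in interacting boson systems, arXiv:2103.11592.

\bibitem{LaR} O.E.~Lanford, D.W.~Robinson: Approach to equilibrium of free
quantum systems, {\em Commun. Math. Phys.} {\bf 24} (1972), 193--210.

\bibitem{LiR} E.H.~Lieb, D.W.~Robinson: The finite group velocity of quantum
spin systems, {\em Commun. Math. Phys.} {\bf 28} (1972), 251--257.

\bibitem{MPPT} C.~Marchioro, A.~Pellegrinotti, M.~Pulvirenti, L.~Triolo:
Velocity of a perturbation in infinite lattice systems, {\em J. Stat. Phys.}
{\bf 19} (1978), 499--510.

\bibitem{Me} N.D.~Mermin: Crystalline order in two dimensions, {\em Phys. Rev.}
{\bf 176} (1968), 250--254.

\bibitem{Na} H.~Narnhofer: Time asymptotics for interacting systems,
arXiv:2010.15481.

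\bibitem{NT1} H.~Narnhofer, W.~Thirring: Mixing properties of quantum systems,
{\em J. Stat. Phys.} {\bf 57} (1989), 811--825.

\bibitem{NT2} H.~Narnhofer, W.~Thirring: Galilei-invariant quantum field
theories with pair interaction: a review, {\em Int. J. Mod. Phys.} {\bf A6}
(1991), 2937--2970.

\bibitem{Pa} Y.M.~Park: Quantum statistical mechanics for superstable
interactions: Bose--Einstein statistics, {\em J. Stat. Phys.} {\bf 40} (1985),
259--302.

\bibitem{Ro} D.W.~Robinson: Return to equilibrium, {\em Commun. Math. Phys.}
{\bf 31} (1973), 171--189.

\bibitem{Ru} D.~Ruelle: Analyticity of Green's functions of dilute quantum
gases, {\em J. Math. Phys.} {\bf 12} (1971), 901--903.

\bibitem{YY} C.N.~Yang, C.P.~Yang: Thermodynamics of a one-dimensional system
of bosons with repulsive delta-function interaction, {\em J. Math. Phys.}
{\bf 10} (1969), 1115--1122.

\end{thebibliography}

\end{document}
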